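\documentclass[12pt,a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\SL}{\operatorname{SL}}

\title{Solvable counterexamples to the Subgroup Isomorphism Problem for integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} A finite group is hyperelementary if it has a cyclic normal subgroup of prime power index. Let $U$ be a finite solvable group which has no abelian normal subgroup with hyperelementary quotient. We construct a finite solvable group $G$ such that $U$ embeds in $V(\Z G)$, the group of units of augmentation 1 in $\Z G$, but not in $G$. This applies to $\SL(2,3)$, to all solvable groups of Fitting length at least 4 and to certain groups of nilpotency class 2. In particular no Sylow-like theorem holds for the nilpotent subgroups of $V(\Z G)$, even if $G$ is solvable.\\

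For a finite group $G$ we write $V(\Z G)$ for the group of units of augmentation 1 in $\Z G$. Two of its subgroups are called rationally conjugate if they are conjugate by a unit of $\Q G$. Since the thesis of G.~Higman one has wanted to know whether $V(\Z G)$ has any finite subgroups beyond copies of the subgroups of $G$. H.~J.~Zassenhaus expected that every finite subgroup is rationally conjugate to a subgroup of $G$, and A.~Weiss confirmed this for nilpotent $G$ \cite{Weiss}. It fails in general \cite{Roggenkamp}, even for cyclic subgroups \cite{EM}. For $p$-subgroups there are positive results, the Sylow-like theorems, for classes of solvable groups \cite{KR}, \cite{DJ} and for $\operatorname{PSL}(2,p)$ and $\operatorname{PSL}(2,2^f)$ \cite{MarSylow}.

If one asks only for the isomorphism type, one arrives at the Subgroup Isomorphism Problem of W.~Kimmerle: for which finite groups $U$ does an embedding of $U$ in $V(\Z G)$ always imply an embedding of $U$ in $G$? The answer is positive for cyclic $p$-groups \cite{CL}, for $C_p\times C_p$ \cite{Kimmerle}, \cite{HertweckCpCp} and for $C_4\times C_2$ \cite{MarSIP}; see \cite{PRV} for recent work. All negative answers recorded in the survey \cite{Survey} go back to M.~Hertweck's counterexample to the isomorphism problem \cite{HertweckIso}, a solvable group of order $2^{21}\cdot 97^{28}$.

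We show that a positive answer is possible only for groups of a very restricted shape, and that this remains so if only solvable groups are considered. Recall that a finite group is {\bf hyperelementary} if it has a cyclic normal subgroup of prime power index. We prove:\\

{\bf Theorem 1:} Let $U$ be a finite group and $b$ a positive integer. There is a finite group $G$ with a solvable normal subgroup $N$ and $G/N=U$ such that the following holds.
\begin{enumerate}
\item[a)] $V(\Z G)$ has a subgroup $U^*$ which the natural map $\Z G\to\Z U$ sends isomorphically onto $U$. Every hyperelementary subgroup of $U^*$, in particular every $p$-subgroup and every cyclic subgroup, is rationally conjugate to a subgroup of $G$.
\item[b)] Every subgroup of $G$ of order at most $b$ has an abelian normal subgroup with hyperelementary quotient.
\end{enumerate}
If $U$ has odd order, then $G$ can be chosen of odd order.\\

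{\bf Theorem 2:} Let $U$ be a finite group which has no abelian normal subgroup with hyperelementary quotient. Then there is a finite group $G$, solvable if $U$ is solvable, such that $U$ embeds in $V(\Z G)$ but not in $G$. In particular such a solvable $G$ exists if $U$ is
\begin{enumerate}
\item[(i)] the group $\SL(2,3)$ of order 24,
\item[(ii)] a solvable group of Fitting length at least 4, or
\item[(iii)] a nilpotent group with at least two Sylow subgroups which are not abelian-by-cyclic, e.g.\ the direct product of extraspecial groups of orders $2^5$ and $3^5$.\\
\end{enumerate}

The proof has two parts. Proposition \ref{lifting} says that $U$ lifts from $G/N$ to $V(\Z G)$ as soon as its hyperelementary subgroups lift to $G$ in a compatible way, provided most simple $G$-modules are almost free over these lifts. We then construct extensions which satisfy these conditions and in which no other subgroup of $U$ lifts.

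The plan of building a module at each prime and then gluing is that of G.~Cliff and Weiss \cite{CW} and of F.~Eisele and L.~Margolis \cite{EM}, and our gluing step follows \cite{EM}. The use of induction theorems to assemble a global object from proper subgroups is in the spirit of R.~Oliver's fixed point free actions \cite{Oliver}. Step b) in the proof of Proposition \ref{thin} is a case of the fixed point theorem for profinite trees \cite{ZM}; we include a direct argument.

\section{Lifts and known results}

Theorem 1 is trivial for $U=1$, so from now on $U$ is a fixed non-trivial finite group. We denote by $\HH$ the set of its hyperelementary subgroups. Hyperelementary groups are supersolvable, and their subgroups and quotients are hyperelementary.

An {\bf extension} of $U$ is a finite group $G$ together with an epimorphism $\pi:G\to U$. We also write $\pi$ for the induced map of group rings. A {\bf lift} of $H\le U$ is a subgroup of $G$ which $\pi$ maps isomorphically onto $H$. A {\bf system of lifts} is a set $\LL$ of lifts of members of $\HH$ such that
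\begin{itemize}
\item $\LL$ is closed under conjugation in $G$ and under taking subgroups, and
\item for each $H\in\HH$ the lifts of $H$ in $\LL$ form exactly one class under conjugation by $\ker\pi$.
\end{itemize}
We call the extension {\bf $b$-thin} if for every $J\le G$ with $|J|\le b$ the group $\pi(J)$ is hyperelementary and $J\cap\ker\pi$ is abelian.

Hyperelementary groups enter through the induction theorem of L.~Solomon.

\begin{lemma}[{\cite[Th. 8.10]{Isaacs}}]\label{solomon}
There are integers $a_H$ such that $1_U=\sum_{H\in\HH}a_H\Ind_H^U1_H$.
\end{lemma}

We fix such integers and set
$$a=\sum_{H\in\HH}|a_H|,\qquad \varepsilon=\frac{1}{5a|U|^2}.$$
Comparing degrees gives $\sum_H a_H/|H|=1/|U|$. By Frobenius reciprocity, class functions $\alpha,\beta$ on $U$ satisfy
\begin{equation}\label{recip}
\langle\alpha,\beta\rangle_U=\sum_{H\in\HH}a_H\langle\alpha|_H,\beta|_H\rangle_H .
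\end{equation}

\begin{lemma}[{\cite[VI.9.6]{Huppert}}]\label{huppert}
A finite group whose proper subgroups are all supersolvable is solvable. Hence a finite group which is not hyperelementary has a solvable subgroup which is not hyperelementary.
\end{lemma}

\begin{lemma}[{\cite[Lemma 37.6]{Sehgal}}]\label{conj}
Let $\sigma$ be an isomorphism from a subgroup $L$ of $G$ onto a subgroup of $V(\Z G)$. If $\chi(\sigma(x))=\chi(x)$ for all $x\in L$ and all irreducible complex characters $\chi$ of $G$, then $\sigma(L)$ and $L$ are rationally conjugate.
\end{lemma}

To pass from $p$-adic to integral units we need two facts on reduced norms. The second is Eichler's strong approximation theorem.

\begin{lemma}[{\cite[Th. 33.4]{Reiner}, \cite[Th. 7.12]{PR}}]\label{eichler}
The reduced norm of a central simple algebra over a $p$-adic field is surjective. Let $\mathfrak A$ be a finite-dimensional semisimple $\Q$-algebra, none of whose simple components is a division algebra. Then the group $\SL_1(\mathfrak A)$ of elements of reduced norm 1 is dense in the restricted product of the groups $\SL_1(\Q_p\otimes\mathfrak A)$ over all primes $p$.
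\end{lemma}

We use the standard theory of lattices over the $p$-adic integers $\Z_p$, see \cite{CR}. In particular indecomposable lattices have local endomorphism rings, the Krull-Schmidt theorem holds, and projective lattices are determined by their characters. For a $G$-module $Y$ and $K\trianglelefteq G$ we denote by $Y_K$ the largest quotient of $Y$ on which $K$ acts trivially.

Let $S$ be a simple $\F_pG$-module and $Y$ a $\Z_pG$-lattice. We write $h_S(Y)$ for the dimension of $\Hom_G(Y,S)$ over $\F_p$, and $f_S(Y)$ for the dimension of the subspace of those maps which factor through a projective $\Z_pG$-module. Both numbers are additive in $Y$.

\begin{lemma}\label{surj}
Let $A$ and $B$ be $\Z_pG$-lattices with $f_S(A)\ge h_S(B)$ for all simple $\F_pG$-modules $S$. Then there is an epimorphism $A\to B$.
\end{lemma}

{\it Proof:} Let $Q_S$ be the projective cover of $S$ over $\Z_pG$ and let $d_S=\dim\End_G(S)$. A map $Y\to S$ which factors through a projective module factors through $Q_S$. If it is non-zero, then the resulting map $Y\to Q_S$ is onto and splits. So $f_S(A)/d_S$ is the multiplicity of $Q_S$ as a direct summand of $A$. The multiplicity of $Q_S$ in the projective cover of $B$ is $h_S(B)/d_S$. Thus this cover is a direct summand of $A$.\\

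\section{Proof of the results}

We first show that a system of lifts allows us to lift permutation modules and their summands.

\begin{lemma}\label{full}
Let $G_0$ be an extension of $U$ with kernel $R$ and a system of lifts $\LL$. Let $\mathcal P$ be the class of direct summands of finite direct sums of modules $\Z_p[G_0/L]$ with $L\in\LL$, and let $Y,Y'\in\mathcal P$.
\begin{enumerate}
\item[a)] If $Y$ is indecomposable, then $Y_R$ is zero or indecomposable.
\item[b)] If $Y_R\cong Y'_R$, then $Y\oplus Z\cong Y'\oplus Z'$ for direct summands $Z$ of $Y'$ and $Z'$ of $Y$ with $Z_R=Z'_R=0$.
\end{enumerate}
\end{lemma}

{\it Proof:} We claim that $\Hom_{G_0}(Y,Y')\to\Hom_U(Y_R,Y'_R)$ is onto. It suffices to treat $Y=\Z_p[G_0/L]$ and $Y'=\Z_p[G_0/L']$, where $L,L'\in\LL$ lift $H$ and $H'$. The map in question is then the map of fixed points $\Z_p[G_0/L']^L\to\Z_p[U/H']^H$.

Let $y\in U/H'$ have stabilizer $Q$ in $H$, and let $\tilde Q$ be the lift of $Q$ contained in $L$. The stabilizer of a point of $G_0/L'$ above $y$ lies in $\LL$ and contains a lift of $Q$, which is $R$-conjugate to $\tilde Q$. So $\tilde Q$ fixes a point $\tilde y$ above $y$. The $L$-orbit of $\tilde y$ maps bijectively onto the $H$-orbit of $y$. Since the orbit sums span the fixed points, the claim follows.

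If $Y$ is indecomposable, then $\End_U(Y_R)$ is therefore a quotient of a local ring, and this gives a). Let $Y$ and $Y'$ be indecomposable with $Y_R\cong Y'_R\ne0$. Lift an isomorphism and its inverse to maps $\alpha:Y\to Y'$ and $\beta:Y'\to Y$. Then $\beta\alpha$ is a unit of the local ring $\End_{G_0}(Y)$, so $Y\cong Y'$. Now b) follows from the Krull-Schmidt theorem.\\

\begin{prop}\label{lifting}
Let $\pi:G\to U$ be an extension with kernel $N$, and let $K\le N$ be normal in $G$. Let $G_0\le G$ satisfy $\pi(G_0)=U$ and $G_0\cap N\le K$, and let $\LL$ be a system of lifts in $G_0$. Assume:
\begin{enumerate}
\item[$(*)$] If $k$ is an algebraically closed field, $S$ is a simple $kG$-module on which $K$ acts non-trivially and $L\in\LL$, then $S|_L$ has a free direct summand of codimension at most $\varepsilon\dim S$.
\end{enumerate}
Then there is a homomorphism $\sigma:U\to V(\Z G)$ with $\pi\sigma={\rm id}_U$ such that $\sigma(\pi(L))$ is rationally conjugate to $L$ for every $L\in\LL$.
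\end{prop}

{\it Proof:} Set $R=G_0\cap N$, $\bar G=G/K$ and $\bar U=G_0K/K$. Then $\bar U\cong U$ is a complement to $N/K$ in $\bar G$, and we write $\bar u$ for the element of $\bar U$ above $u\in U$. For each $H\in\HH$ choose a lift $\tilde H\in\LL$, and set
$$\theta=\sum_{H\in\HH}a_H\Ind_{\tilde H}^G1.$$
Since $G/\tilde H$ consists of $|U:H|$ regular $N$-orbits, $\theta|_N$ is the regular character of $N$. There are four steps.
\begin{enumerate}
\item[a)] For each prime $p$ we construct a $\Z_pG$-lattice $M_p$ with character $\theta$ which is free of rank one over $\Z_pN$ and satisfies $(M_p)_K\cong\Z_p[\bar G/\bar U]$.
\item[b)] From these we obtain a copy of $U$ in $\Q G$ which is conjugate into $\Z_pG$ for each $p$.
\item[c)] We compute the character values of this copy.
\item[d)] We conjugate it into $\Z G$.
\end{enumerate}

{\it Step a).} Let $P$ be a Sylow $p$-subgroup of $U$. The trivial module is a direct summand of $\Z_p[U/P]$. So by Lemma \ref{full} there is a direct summand $M$ of $\Z_p[G_0/\tilde P]$ with $M_R\cong\Z_p$. For $H\in\HH$ let $M_H=M\otimes\Z_p[U/H]$. This is a summand of $\Z_p[G_0/\tilde P\times U/H]$, which is a sum of at most $|U|$ modules $\Z_p[G_0/L]$ with $L\in\LL$. Both $M_H$ and $\Z_p[G_0/\tilde H]$ have $R$-coinvariants $\Z_p[U/H]$. Hence Lemma \ref{full} b) yields $Z^+,Z^-\in\mathcal P$ with $Z^+_R=Z^-_R=0$ and
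\begin{equation}\label{green}
[Z^+]-[Z^-]=\sum_{H\in\HH}a_H\big([\Z_p[G_0/\tilde H]]-[M_H]\big)
\end{equation}
in the Grothendieck group of lattices with respect to direct sums. Moreover $Z^+$ is a summand of a sum of at most $a|U|$ modules $\Z_p[G_0/L]$. Set
$$A=\Ind_{G_0}^G(M\oplus Z^+),\qquad B=\Ind_{G_0}^GZ^-.$$
By Lemma \ref{solomon} the character of $\sum_H a_H[M_H]$ is that of $M$. So $[A]-[B]$ has character $\theta$. Both lattices are projective over $N$, and we have $A_K\cong\Z_p[\bar G/\bar U]$ and $B_K=0$.

We check the hypothesis of Lemma \ref{surj}. Let $S$ be a simple $\F_pG$-module, of dimension $s$. If $K$ acts trivially on $S$, then $h_S(B)=0$. So assume it does not. Over $\overline{\F}_p$ the module $S$ is a sum of Galois conjugate simple modules, so by the Noether-Deuring theorem the conclusion of $(*)$ holds for $S$. For $L\in\LL$ this gives
\begin{equation}\label{fix}
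\Big|\dim S^L-\frac{s}{|L|}\Big|\le\varepsilon s .
\end{equation}
We have $\Hom_G(\Z_p[G/L],S)=S^L$, and the elements of $(\sum_{x\in L}x)S$ correspond to maps which factor through $\Z_pG$. So $h_S-f_S$ is at most $\varepsilon s$ on $\Z_p[G/L]$. As $h_S-f_S$ is additive and non-negative, we get
\begin{equation}\label{hf}
h_S(A)-f_S(A)\le(1+a|U|)\,\varepsilon s .
\end{equation}
Consider the $\F_pU$-module $W=\Hom_R(M,S)$. By \eqref{green} and Frobenius reciprocity
\begin{equation}\label{hh}
h_S(A)-h_S(B)=\sum_Ha_H\dim S^{\tilde H}+\Big(\dim W^U-\sum_Ha_H\dim W^H\Big).
\end{equation}
The first sum is at least $s/|U|-a\varepsilon s$ by \eqref{fix}. The module $W$ is a summand of $\Hom_R(\Z_p[G_0/\tilde P],S)\cong\Ind_P^U(S|_{\tilde P})$. So it is the sum of a projective module and a module of dimension at most $|U|\varepsilon s$. A projective module lifts to $\Z_pU$ without changing the dimensions of the spaces of fixed points, so by \eqref{recip} it contributes nothing to the bracket in \eqref{hh}. Thus the bracket has absolute value at most $(1+a)|U|\varepsilon s$. Together with \eqref{hf} this shows
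$$f_S(A)-h_S(B)\ \ge\ \frac{s}{|U|}-\big(a+(1+a)|U|+1+a|U|\big)\varepsilon s\ \ge\ \frac{s}{|U|}-5a|U|\varepsilon s=0 .$$

So there is an epimorphism $A\to B$. Let $M_p$ be its kernel, which has character $\theta$. The epimorphism splits over $N$. Hence $(M_p)_K\cong A_K$, and $M_p$ is projective over $N$. Its character on $N$ is regular, so it is free of rank one over $\Z_pN$.\\

{\it Step b).} By a) $\theta$ is a proper character. It is also an integral combination of characters of $\Q G$-modules, so it is afforded by a $\Q G$-module $M_0$. Comparing characters we see that $M_0$ is free of rank one over $\Q N$ and that $(M_0)_K\cong\Q[\bar G/\bar U]$.

Let $(\mathcal O,Y)$ be either $(\Q,M_0)$ or $(\Z_p,M_p)$, and fix an identification $Y_K=\mathcal O[\bar G/\bar U]$. The coset $\bar U$ generates $Y_K$ freely over $\mathcal O[N/K]$. Since $\mathcal ON$ is semilocal, units of $\mathcal O[N/K]$ lift to units of $\mathcal ON$. So $Y$ has a free generator $y$ over $\mathcal ON$ which maps to the coset $\bar U$.

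For $u\in U$ let $\mathcal ON_u$ be the $\mathcal O$-span of $\pi^{-1}(u)$. The map $x\mapsto xy$ is a bijection from $\mathcal ON_u$ to $Y$. So exactly one element of $\mathcal ON_u$ fixes $y$. By uniqueness, sending $u$ to this element is a homomorphism from $U$ to $(\mathcal OG)^\times$, and the image of this element in $\mathcal O\bar G$ is $\bar u$. We obtain in this way generators $y_0\in M_0$, $y_p\in M_p$ and homomorphisms
$$\tau:U\to(\Q G)^\times,\qquad \tau_p:U\to(\Z_pG)^\times .$$

The modules $\Q_p\otimes M_p$ and $\Q_p\otimes M_0$ have the same character, and each is the direct sum of $\Q_p[\bar G/\bar U]$ and a module without $K$-fixed points. So there is an isomorphism between them which is the identity on $\Q_p[\bar G/\bar U]$. It sends $y_p$ to $x_py_0$ for a unit $x_p$ of $\Q_pN$ with image 1 in $\Q_p\bar G$. By uniqueness $\tau_p=x_p\tau x_p^{-1}$. For almost all $p$ we have $\tau(U)\subseteq\Z_pG$, and for these we replace $x_p$ by 1. Then
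\begin{equation}\label{local}
x_p\tau(U)x_p^{-1}\subseteq\Z_pG\quad\text{for all }p .
\end{equation}

{\it Step c).} Let $\chi$ be an irreducible complex character of $G$. For $u\in U$ let $\tilde u$ be a preimage of $u$ lying in some member of $\LL$, and set $\tilde\chi(u)=\chi(\tilde u)$. Since $\LL$ is a system of lifts, $\tilde\chi$ is a well-defined class function on $U$.

Let $E$ be a $\C U$-module with character $\psi$, and regard $\C G$ as a right $\C U$-module via $\tau$. It is the direct sum of the spaces $\C N\tau(u)$. Therefore $g\otimes w\mapsto gy_0\otimes\pi(g)w$ defines an isomorphism of $\C G$-modules $\C G\otimes_{\C U}E\to M_0\otimes_\Q E$. Using \eqref{recip} we get
$$\langle\chi\circ\tau,\psi\rangle_U=\langle\chi,\theta\cdot(\psi\circ\pi)\rangle_G=\sum_Ha_H\langle\tilde\chi|_H,\psi|_H\rangle_H=\langle\tilde\chi,\psi\rangle_U .$$
As $\psi$ was arbitrary, this means
\begin{equation}\label{char}
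\chi(\tau(u))=\chi(\tilde u)\quad\text{for all }u\in U .
\end{equation}
Consider the idempotent $\eta=\frac1{|U|}\sum_{u\in U}\tau(u)$. We have $\chi(\eta)=\sum_Ha_H\langle\chi|_{\tilde H},1\rangle$. If $K\not\le\ker\chi$, then by $(*)$ this number differs from $\chi(1)/|U|$ by at most $a\varepsilon\chi(1)$. So in this case $0<\chi(\eta)<\chi(1)$.\\

{\it Step d).} Write $\Q G=\Q\bar G\times\mathfrak A$ and $\mathfrak A_p=\Q_p\otimes\mathfrak A$. By c) the image of $\eta$ in each simple component of $\mathfrak A$ is neither 0 nor 1. So none of these components is a division algebra.

Let $\eta'$ be the image of $\eta$ in $\mathfrak A$. For each unit $c$ of $\eta'\mathfrak A_p\eta'$ the element $(1,c+1-\eta')$ of $\Q_pG$ commutes with $\tau(U)$. By Lemma \ref{eichler} the reduced norm of $c+1-\eta'$ can be any unit of the centre of $\mathfrak A_p$. Multiplying $x_p$ from the right by such an element, we may assume in \eqref{local} that $x_p=(1,x_p')$ with $x'_p\in\SL_1(\mathfrak A_p)$. Almost all $x_p$ are still 1.

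The families $(w_p)$ with $w_p\in\SL_1(\mathfrak A_p)$ and $(1,w_p)\in(\Z_pG)^\times$ for all $p$ form an open subgroup of the restricted product. By Lemma \ref{eichler} there are such a family and an element $x\in\SL_1(\mathfrak A)$ with $x=w_px'_p$ for all $p$. Set
$$\sigma(u)=(1,x)\,\tau(u)\,(1,x)^{-1}.$$
By \eqref{local} this element of $\Q G$ lies in $\Z_pG$ for all $p$, hence in $\Z G$. Its image in $\Z\bar G$ is $\bar u$. So it has augmentation 1 and $\pi(\sigma(u))=u$. The statement on rational conjugacy follows from \eqref{char} and Lemma \ref{conj}.\\

We next construct extensions in which the hyperelementary subgroups of $U$ lift and no others do. Fix $b\ge1$ and set $e=|U|^b$.

\begin{prop}\label{thin}
There is a $b$-thin extension $G_0$ of $U$ which has a system of lifts and whose kernel $R$ is solvable, of order divisible only by primes dividing $|U|$.
\end{prop}

{\it Proof:} Let $X$ be the graph whose vertex set is the disjoint union of the $U$-sets $U/H$ with $H\in\HH$, with one directed edge for each ordered pair of distinct vertices. Then $U$ acts faithfully on the connected graph $X$, and a subgroup fixes a vertex if and only if it is hyperelementary.

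Let $F$ be the group of all automorphisms of the universal cover $\tilde X$ which cover an element of $U$. The kernel of $F\to U$ is a finitely generated free group $\Phi$. Set
$$\Phi_0=\Phi,\qquad\Phi_{i+1}=[\Phi_i,\Phi_i]\,\Phi_i^{\,e},\qquad F_i=F/\Phi_i,\qquad X_i=\tilde X/\Phi_i .$$
Each $F_i$ is an extension of $U$ whose kernel $\Phi/\Phi_i$ is solvable and involves only primes dividing $|U|$. It acts on the finite graph $X_i$, and its kernel acts freely with quotient $X$.\\

{\it Step a): The subgroups of $F_i$ which fix a vertex of $X_i$ form a system of lifts.} The stabilizer of a vertex of $X_i$ maps isomorphically onto the stabilizer of its image in $X$. So these subgroups are lifts of members of $\HH$, every $H\in\HH$ has such a lift, and the closure properties are clear.

Let $L$ and $L'$ be lifts of $H$ which fix vertices $x$ and $x'$, lying above $y$ and $y'$. If $y\ne y'$, then $H$ fixes the edge from $y$ to $y'$, and so $L$ fixes the unique lift of this edge which starts at $x$. In any case $L$ fixes a vertex above $y'$. After conjugation by an element of $\Phi/\Phi_i$ the group $L$ therefore fixes $x'$, and then $L=L'$.\\

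{\it Step b): For large $n$ only hyperelementary subgroups of $U$ have a lift in $F_n$.} By Lemma \ref{huppert} it suffices to show that a solvable $H\le U$ which has a lift in every $F_i$ is hyperelementary. There are only finitely many lifts in each $F_i$, so we can choose them compatibly. Then $H$ acts on all $X_i$, and the covering maps are equivariant.

For $J\le H$ and a prime $q$ dividing $|U|$ consider the fixed subgraphs $X_i^J$ and set
$$C^j(J,q)=\varinjlim_i C^j(X_i^J,\F_q),\qquad H^j(J,q)=\varinjlim_i H^j(X_i^J,\F_q),$$
using cellular cochains. Every homomorphism $\Phi_i\to\F_q$ vanishes on $\Phi_{i+1}$, so $H^1(1,q)=0$. Restriction to a subgraph is onto on $H^1$, so $H^1(J,q)=0$ for all $J$. The space $H^0(J,q)$ consists of the locally constant functions on the inverse limit of the sets of components of the $X_i^J$. Call $J$ {\it good} if this limit is one point. Equivalently, $H^0(J,q)$ has dimension one for some, and then for every, $q$. The trivial group is good.

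Let $J_0$ be a good normal subgroup of $J$ of prime index $p$, and set $C=J/J_0$. Then
$$0\longrightarrow\F_p\longrightarrow C^0(J_0,p)\longrightarrow C^1(J_0,p)\longrightarrow0$$
is an exact sequence of $\F_pC$-modules. The group $C$ permutes the directed cells of $X_i^{J_0}$, freely outside $X_i^J$. So restriction to $X_i^J$ gives natural isomorphisms $H^t(C,C^j(J_0,p))\cong C^j(J,p)$ for all $t\ge1$. The long exact cohomology sequence around $H^2(C,\F_p)=\F_p$ now gives an exact sequence
$$0\longrightarrow H^1(J,p)\longrightarrow\F_p\longrightarrow H^0(J,p)\longrightarrow0 .$$
Since $H^1(J,p)=0$, the group $J$ is good. By induction along a composition series $H$ is good. In particular $H$ fixes a vertex of $X_0=X$, so it is hyperelementary.\\

{\it Step c): Every element of order at most $b$ in $\Phi/\Phi_{n+1}$ lies in $\Phi_n/\Phi_{n+1}$.} Assume that $\gamma\in\Phi\setminus\Phi_n$ has order $d\le b$ modulo $\Phi_{n+1}$. Passing to a power we may assume that $\gamma$ has prime order $p$ modulo $\Phi_n$, and then $p$ divides $|U|$. The group $\Psi=\langle\gamma\rangle\Phi_n$ is free. So the epimorphism $\Psi\to\Psi/\Phi_n\cong\Z/p\Z$ lifts to a homomorphism $\alpha:\Psi\to\Z$. We have $\alpha(\gamma)\notin p\Z$ and $\alpha(\Phi_n)\subseteq p\Z$, hence $\alpha(\Phi_{n+1})\subseteq pe\Z$. Thus $pe$ divides $d\alpha(\gamma)$, and so $p^{b+1}$ divides $d$. This contradicts $d\le b$.\\

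Now take $n$ as in b), and let $G_0=F_{n+1}$ and $R=\Phi/\Phi_{n+1}$. Let $J\le G_0$ have order at most $b$. By c) the group $J\cap R$ lies in the abelian group $\Phi_n/\Phi_{n+1}$. So the image of $J$ in $F_n$ is a lift of $\pi(J)$, and $\pi(J)$ is hyperelementary by b).\\

It remains to enlarge $G_0$ so that $(*)$ holds. For this we use wreath products. Let $G_1$ be an extension of $U$ with kernel $D$, and let $\Gamma=\Gamma_0\rtimes U$ be a finite group acting on a finite set $\Omega$. Write $\bar\gamma$ for the image of $\gamma\in\Gamma$ in $U$, and define
$$G_1[\Gamma]=\{(f,\gamma)\in G_1^{\Omega}\rtimes\Gamma\ |\ \pi(f(\omega))=\bar\gamma\text{ for all }\omega\in\Omega\}.$$
This is an extension of $U$ with kernel $D^\Omega\rtimes\Gamma_0$. We regard $G_1$ as a subgroup of it by sending $g$ to $(f_g,\pi(g))$, where $f_g$ is the constant function with value $g$.

\begin{lemma}\label{wreath}
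Let $G_1$ be $b$-thin. Assume that every subgroup of $\Gamma$ of order at most $b$ fixes a point of $\Omega$, and meets $\Gamma_0$ in an abelian group acting trivially on $\Omega$. Then $G_1[\Gamma]$ is $b$-thin.
\end{lemma}

{\it Proof:} Let $J\le G_1[\Gamma]$ have order at most $b$, and let its image in $\Gamma$ fix $\omega$. Then $(f,\gamma)\mapsto f(\omega)$ is a homomorphism $J\to G_1$ compatible with the maps to $U$. So the image of $J$ in $U$ is hyperelementary. The intersection of $J$ with the kernel lies in the direct product of $D^\Omega$ and an abelian group. Its projection to each factor $D$ has order at most $b$, and so is abelian. Hence the intersection is abelian.\\

{\it Proof of Theorem 1:} Let $G_0$, $R$ and the system of lifts $\LL$ be as in Proposition \ref{thin}. We apply the wreath construction twice.

First let $m=|R|$ and let $C$ be cyclic of order $me$. Let $C\times U$ act on $\Z/m\Z$, with a generator of $C$ acting as translation by 1 and with $U$ acting trivially. The order of an element of $C$ involves only primes dividing $|U|$. If it is at most $b$, it therefore divides $e$, and the element acts trivially. So $G_1=G_0[C\times U]$ is $b$-thin by Lemma \ref{wreath}. Its kernel is $D=R^m\rtimes C$. Modulo the commutator subgroup $D'$ an element $(x,\dots,x)$ of $R^m$ is congruent to $(x^m,1,\dots,1)=1$. Hence $R\le D'$.

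Next choose an integer $r\ge1$ and then an odd prime $\ell>b$ such that
\begin{equation}\label{choice}
|U|\,2^{-r}+\frac{2r|U|^2}{\ell}\le\varepsilon .
\end{equation}
Let $T$ be the regular $\F_\ell U$-module and let $T\rtimes U$ act on the set $T$ by affine maps. A subgroup of order at most $b$ has order prime to $\ell$. So it meets $T$ trivially and fixes the barycentre of any of its orbits. Hence
$$G=G_1[T\rtimes U]$$
is $b$-thin, which is part b) of the Theorem. Its kernel $N=D^T\rtimes T$ is solvable, and $\ell$ is the only prime which divides $|G|$ but not $|U|$. The subgroup $K=(D')^T$ is normal in $G$, and $G_0\le G_1\le G$ satisfies $G_0\cap N=R\le K$. So part a) follows from Proposition \ref{lifting}, with $U^*=\sigma(U)$, once we have verified $(*)$.\\

Let $k$, $S$ and $L$ be as in $(*)$. By Clifford's theorem $S$ is the direct sum of its homogeneous components $S_\varphi$ for $D^T$. They are permuted transitively by $G$, so they have equal dimension. Each is indexed by a family $\varphi=(\varphi_t)_{t\in T}$ of simple $kD$-modules and is a multiple of $\bigotimes_t\varphi_t$. Set
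$$\Sigma(\varphi)=\{t\in T\ |\ \dim\varphi_t\ge2\}.$$
This set is not empty, because $K$ acts non-trivially. The group $G$ permutes the sets $\Sigma(\varphi)$ through the affine action, so they all have the same size $s$. Let $L_\varphi$ be the stabilizer of $S_\varphi$ in $L$.

Call a point of $T$ {\it regular} if its stabilizer in $U$ is trivial. Call $\varphi$ {\it admissible} if $L_\varphi=1$ or if $\Sigma(\varphi)$ contains at least $r|U|$ regular points. This property is invariant under $L$. As an $L$-module, $S$ is the sum of the modules $\Ind_{L_\varphi}^LS_\varphi$, where $\varphi$ runs through representatives of the $L$-orbits. So by \eqref{choice} it suffices to prove:
\begin{enumerate}
\item[(i)] If $\varphi$ is admissible, then the $kL_\varphi$-module $S_\varphi$ has a free direct summand of codimension at most $|U|2^{-r}\dim S_\varphi$.
\item[(ii)] The proportion of components which are not admissible is at most $2r|U|^2/\ell$.
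\end{enumerate}

In (i) we may assume that $L_\varphi\ne1$. Then $\Sigma(\varphi)$ contains points $t_1,\dots,t_r$ in distinct regular $L_\varphi$-orbits. For $t\in T$ let $\mathcal E_t$ be the subalgebra of $\End_k(S_\varphi)$ generated by the $t$-th copy of $D$. It is a full matrix algebra of degree $\dim\varphi_t$, and the $\mathcal E_t$ generate their tensor product. For $x\in L_\varphi$ we have $x\mathcal E_tx^{-1}=\mathcal E_{xt}$.

In $\mathcal E_{t_j}$ write 1 as a sum of orthogonal primitive idempotents $e_{j,1},\dots,e_{j,d_j}$, where $d_j\ge2$. For each function $i$ which assigns to every pair $(j,x)\in\{1,\dots,r\}\times L_\varphi$ a number $i(j,x)\in\{1,\dots,d_j\}$, set
$$e_i=\prod_{j,x}x\,e_{j,i(j,x)}\,x^{-1}.$$
The factors lie in distinct algebras $\mathcal E_t$. So $S_\varphi$ is the direct sum of the spaces $e_iS_\varphi$, and these have equal dimension. The group $L_\varphi$ permutes them as it permutes the functions $i$ by translation in $x$. A non-trivial element of $L_\varphi$ fixes a proportion of at most $\prod_jd_j^{-1}\le2^{-r}$ of these functions. The spaces $e_iS_\varphi$ for which $i$ has trivial stabilizer add up to a free direct summand, and (i) follows.

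For (ii) we consider one $T$-orbit of components at a time. Fix $\varphi$ and set $\Sigma=\Sigma(\varphi)$, so that $\Sigma(t\varphi)=t+\Sigma$. We bound the proportion of those $t\in T$ for which $t\varphi$ is not admissible. For $1\ne u\in U$ the linear map $t\mapsto ut-t$ is non-zero, so each of its fibres has at most $|T|/\ell$ elements. In particular the proportion of non-regular points in $T$ is at most $|U|/\ell$.

Assume first that $s\ge2r|U|$. On average $t+\Sigma$ contains at most $s|U|/\ell$ non-regular points. If $t\varphi$ is not admissible, it contains more than $s/2$ of them. So the proportion of such $t$ is at most $2|U|/\ell$.

Assume now that $s<2r|U|$, and fix $t_0\in\Sigma$. If $t\varphi$ is not admissible, then $L_{t\varphi}\ne1$. So $u(t+\Sigma)=t+\Sigma$ for some $1\ne u\in U$, and hence $ut-t\in\Sigma-ut_0$. The proportion of such $t$ is at most $|U|s/\ell\le2r|U|^2/\ell$. This proves (ii) and completes the proof of the Theorem.\\

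{\it Proof of Theorem 2:} Apply Theorem 1 with $b=|U|$. By a) the group $U$ embeds in $V(\Z G)$, and by b) it does not embed in $G$. If $U$ is solvable, then so is $G$.

It remains to check that the listed groups satisfy the hypothesis. The quotients of $\SL(2,3)$ by abelian normal subgroups are $\SL(2,3)$ and $A_4$, and these are not supersolvable. An abelian-by-hyperelementary group has Fitting length at most 3. A hyperelementary group has non-cyclic Sylow subgroups for at most one prime. So in an abelian-by-hyperelementary group all Sylow subgroups, except those for one prime, are abelian-by-cyclic. Finally an extraspecial group of order $p^5$ is not abelian-by-cyclic: a normal subgroup with cyclic quotient has index at most $p$, and is therefore not abelian.\\

{\bf Remark:} Taking for $U$ the direct product of all solvable groups of order at most $n$, and $b=n$, we obtain a solvable group $G$ such that $V(\Z G)$ contains every solvable group of order at most $n$, while the subgroups of $G$ of order at most $n$ have Fitting length at most 3.

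Theorem 2 reduces the Subgroup Isomorphism Problem to groups which are abelian-by-cyclic modulo a single prime, i.e.\ which have an abelian-by-cyclic normal subgroup of prime power index. For these groups our argument gives nothing. They include $A_4$, $S_4$ and all $p$-groups, so we make no claim about the weak Sylow theorem itself. What Theorem 1 does show is that Sylow-like statements cannot be glued across different primes: every $p$-subgroup of $U^*$ is rationally conjugate into $G$, and yet $U^*$ need not embed in $G$, even when it is the direct product of its Sylow subgroups.

\end{document}
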